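\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ld}{\langle}
\newcommand{\rd}{\rangle}
\newcommand{\ol}{\overline}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{On the rational points of non-split Cartan modular curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction, notation and results.}
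We prove that, at a given large prime $p$, at most one $j$-invariant can give
a negative answer to Serre's uniformity question over $\QQ$. This comes out of
a theorem on algebraic points, of arbitrary degree, on the modular curve whose
jacobian is described by Chen's isogeny \cite{Chen,Edi}.

Let $p$ be a large prime and $G=\mathrm{PGL}_2(\FF_p)$. Let $N\subset G$ be the
normalizer of a non-split torus; its order is $2(p+1)$. Let $Y$ be the quotient
by the scalars of the curve $X(p)_\QQ$ of \cite{Edi}. It has two geometric
components, each of them the curve attached to $\Gamma(p)$. We let $G$ act on
it from the left. The quotient $X$ of $Y$ by $N$ is the curve
$X_{\mathrm{ns}}^+(p)$. A point is called \emph{non-CM} if it is neither a cusp
nor a CM point. We write $h(x)$ for the absolute logarithmic height of $j(x)$.

Serre \cite{Serre} asked whether the Galois representation on $E[p]$ is
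surjective for all non-CM elliptic curves $E$ over $\QQ$, once $p$ exceeds an
absolute bound. For $p>37$ the only other possible image is the full normalizer
of a non-split Cartan subgroup, by work of Serre, Mazur \cite{Mazur}, Bilu,
Parent and Rebolledo \cite{BPR}, and Furio and Lombardo \cite{FL}. So the
question concerns $X(\QQ)$. Dogra and Le Fourn \cite{DLF} bound the size of this
set in terms of $p$, using the newforms of analytic rank one. With the same
forms we obtain the following.

\begin{theorem}\label{thm1}
There is an effectively computable $p_0$ such that $X_{\mathrm{ns}}^+(p)$ has at
most one non-CM rational point for every prime $p>p_0$. Hence two non-CM
elliptic curves over $\QQ$ whose representations modulo $p$ are both
non-surjective have the same $j$-invariant.
\end{theorem}

We are not able to exclude the last point. Turcas \cite{Turcas} has recently
deduced a positive answer to Serre's question, with no effective bound, from the
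Bombieri--Lang conjecture. He reports that Alp\"oge has announced that
conjecture, and also an explicit bound in Serre's question, in an archive that
gives the statements and omits the proofs. That bound would supersede
Theorem~\ref{thm1}. It concerns points whose degree is small with respect to
$p$, so it does not give Theorems \ref{thm2} and~\ref{thm3} below. We use none
of these announcements.

Let $\cF$ be the set of newforms of weight two, trivial character and level $p$
or $p^2$. Then $H^0(Y_{\mathbf{C}},\Omega^1)=\bigoplus_{f\in\cF}V_f$, where $V_f$
is an irreducible representation of $G$ of dimension $p-1$, $p$ or $p+1$. The
operator $T_m$ acts on $V_f$ as $a_m(f)=\sqrt m\,\lambda_m(f)$. Indices of Hecke
operators are always prime to~$p$. Let $e_f$ be the idempotent attached to $f$ in
the real Hecke algebra. Let $\cF^+$ be the set of $f$ with $V_f^N\neq0$. By
\cite{Chen,Edi}, these are the forms of level $p^2$ fixed by $w_{p^2}$, and for
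them $\dim V_f^N=1$. Put
$$\cR=\{f\in\cF^+ : L'(f,1)\neq0\}.$$
We identify a point $z$ of $X$ or $Y$ with the class of $z-c$ in
$\jac(\Qbar)\otimes\RR$, where $c$ is a cusp on the same component. By the
Manin--Drinfeld theorem the choice of $c$ is immaterial. The N\'eron--Tate
pairing $\ld\ ,\ \rd$ is normalized as minus the arithmetic intersection pairing,
and $|z|^2=\ld z,z\rd$.

\begin{theorem}\label{thm2}
Let $c_0>0$, and let $p$ exceed an effective constant depending only on $c_0$.
Let $x$ and $y$ be non-CM points of $X(\Qbar)$ with $h(x),h(y)\geq c_0p$. If
$e_fx$ and $e_fy$ are linearly dependent for every $f$ in $\cR$, then the
elliptic curves underlying $x$ and $y$ are isogenous.
\end{theorem}

Theorem~\ref{thm1} is a special case. Indeed, a non-CM point $x$ of $X(\QQ)$ has
$h(x)\geq c_0p$ for an effective absolute $c_0$, by Le Fourn's isogeny estimate
\cite[Theorem~5.2]{LF}. For $f$ in $\cR$ the space $e_f(\jac(X)(\QQ)\otimes\RR)$
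is a line, by Chen's isogeny and the theorems of Gross--Zagier and
Kolyvagin--Logachev (see \cite{DLF} for the form needed here). So two non-CM
rational points come from geometrically isogenous curves. If their
$j$-invariants were different, these curves would have non-trivial rational
cyclic isogenies, and Lemos \cite{Lemos} has shown that this forces surjectivity
for $p>37$. Finally $j(x)$ determines $x$, as the Galois image is the whole
normalizer.

From now on $c_0$ is fixed. All implied constants are effective, and may depend
on~$c_0$. We write $A\preceq B$ if $A\ll_\varepsilon p^\varepsilon B$ for all
$\varepsilon>0$. Put
$$\delta=1/1000,\qquad m_0=p^{3\delta},\qquad m_1=p^{5/4}.$$
For a real function $u$ on $\cF$, put $\Av(u)=p^{-2}\sum_fu(f)$ and
$\|u\|^2=\Av(u^2)$. Functions on subsets of $\cF$ are extended by zero. A
\emph{Hecke polynomial of length $l$} is a function
$\sum_{m\leq l}b_m\lambda_m$ on $\cF^+$, with real $b_m$. For $x$ and $y$ in
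$X(\Qbar)$ we define
$$u_{xy}(f)=p^2\,\ld e_fx,y\rd\big/\sqrt{h(x)h(y)}.$$

\begin{theorem}\label{thm3}
Let $x$ and $y$ be non-CM points of $X(\Qbar)$ of height at least $c_0p$.
\begin{enumerate}
\item If their elliptic curves are not isogenous, then
$\|u_{xy}\|\ll p^{-\delta/7}$.
\item There are Hecke polynomials $H_x$ and $H_y$ of length $m_0$ such that
$$\|u_{xx}-H_x\|+\|u_{yy}-H_y\|\ll p^{-\delta/7},\qquad |H_x|+|H_y|\preceq1,$$
and $\Av(H_xH_y)\gg(\log p)^{-2}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop4}
Let $H$ be a Hecke polynomial of length $m_0^2$ with $|H|\leq1$. Then
$\Av(H)^4\preceq\Av(|H|1_\cR)$.
\end{proposition}

These two statements imply Theorem~\ref{thm2}. Its hypothesis says that
$u_{xx}u_{yy}=u_{xy}^2$ on $\cR$. If the curves are not isogenous, then
Theorem~\ref{thm3} gives $\Av(|H_xH_y|1_\cR)\preceq p^{-\delta/7}$. This
contradicts Proposition~\ref{prop4}.

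Theorem~\ref{thm3} is an inequality of the type of Vojta \cite{Vojta} on
$Y\times Y$, in which the diagonal is replaced by a Hecke operator $t$ chosen in
terms of $x$ and~$y$. Two things make it sharp enough for heights of size~$p$.
First, $t$ commutes with $G$, so that the pair $(x,y)$ provides about $p^4$
points of $Y\times Y$. The idea of using a whole orbit goes back to Bombieri
\cite{Bombieri}. Second, the eigenvalues of $t$ outside $\cF^+$ are at our
disposal. We use them to make $t$ almost orthogonal to the Hecke correspondences,
which are the only obstructions to the ampleness that we need. Heights on squares
of modular curves were used for a related purpose by Parent \cite{Parent}.

\section{Heights on $X$ and $Y$.}
In this section $Z$ is $X$ or $Y$. Formulas for $Y$ are read on one geometric
component. Let $\mu$ be the degree of $j$ on it, so that $\mu\asymp p^2$ for $X$
and $\mu\asymp p^3$ for $Y$. We use adelic line bundles \cite{Zhang}. Sums
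$\sum_v$ run over the places of a large enough number field, with the weights
that give absolute heights.

Let $\ol F=\mu^{-1}j^*\mathcal{O}(1)$, with the Weil metrics. Its height function
is $h/\mu$, and $\ol F^2=0$. Let $\nu_v$ be its curvature measure at $v$. Let
$g_v(z,w)$ be the Green function of $\nu_v$, with singularity $-\log|z-w|_v$ and
with integral zero against $\nu_v$. Comparing Laplacians gives
\begin{equation}\label{eq:fibre}
\sum_{j(w)=\alpha}g_v(z,w)=-\log|j(z)-\alpha|_v+\log^+|j(z)|_v+\log^+|\alpha|_v.
\end{equation}
With this, N\'eron's formula for the height pairing becomes
\begin{equation}\label{eq:neron}
\sum_vg_v(z,w)=\frac{h(z)+h(w)}{\mu}-\ld z,w\rd\qquad(z\neq w).
\end{equation}
It also holds for $z=w$ with $j(z)\neq0,1728,\infty$, if $g_v(z,z)$ is read as
the limit of $g_v(z,w)+\log|j(z)-j(w)|_v$.

At a finite place $v$ we use the following skeleton $S_v$ of $Z$. For $v\nmid p$
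it is the one point given by the smooth model. For $v\mid p$ and $Z=Y$ it is the
graph of the semistable model obtained from \cite[\S2.2]{EP}. This has $p+1$
Igusa vertices, which form the support of $\nu_v$. Each of them is joined to each
Drinfeld vertex by an edge of length $\ll p^{-2}\log p$. (With auxiliary level
structure the nodes have thickness one over a base of ramification index $p^2-1$,
and removing that structure changes this by a bounded factor.) For $Z=X$ we take
the quotient graph. The stabilizer in $N$ of an edge lies in a Borel subgroup,
hence has order at most~2. In both cases $S_v$ has diameter $\ll p^{-2}\log p$,
and $|j|_v\leq1$ on $S_v$.

The next lemma is Mumford's gap principle, with a sharp error term.

\begin{lemma}\label{lem:mumford}
We have $g_v\geq0$ for $v\nmid p\infty$, and $g_v\geq-O(\mu^{-1}\log p)$ for all
$v$. Hence $\ld z,w\rd\leq(h(z)+h(w)+O(\log p))/\mu$ for $z\neq w$.
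\end{lemma}
\begin{proof}
The Green function of $X$ is a sum of $p+1$ values of that of $Y$, so let $Z=Y$.
The function $g_v$ is symmetric, and superharmonic in each variable outside the
support of $\nu_v$. So we may suppose that $z$ and $w$ lie in that support. This
settles the case $v\nmid p\infty$.

Let $v\mid p$. The group $\mathrm{SL}_2(\FF_p)$ permutes the Igusa vertices doubly
transitively, so $g_v(z,z)+p\,g_v(z,w)=0$ for distinct ones. The slopes of
$g_v(z,\cdot)$ are at most~1, so $g_v(z,z)-g_v(z,w)\ll p^{-2}\log p$. The bound
follows.

Let $v\mid\infty$, and $|j(z)|=|j(w)|=1$. Let $K_s$ be the hyperbolic heat kernel
and $g'=2\pi\int_0^\infty(K_s-1/\mathrm{vol})\,ds$. The function
$\int g'(\cdot,w)\,d\nu_v(w)$ is $\mu^{-1}$ times a function of $j$ that does not
depend on $p$. Hence $g_v(z,w)=g'(z,w)+O(1/\mu)$. We have $K_s\geq0$, and
$K_1(z,z)\ll1$ by comparison with level one. Selberg's eigenvalue bound then gives
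$K_s(z,w)-1/\mathrm{vol}\ll e^{-3s/16}$ for $s\geq1$. Now cut the integral at
$s=16\log p$.
\end{proof}

Let $t=\sum t_fe_f$, with $t_f$ real. Let $\ol M_t$ be the nef adelic line bundle
on $Z$, pulled back from the jacobian, whose height function is $|tz|^2$. Write
its class as $d_tF+\xi_t$, with $\xi_t$ of degree zero, and let $m_{t,v}$ be its
curvature. For finite $v$ this measure is supported on $S_v$. At infinity it is
$2\sum|t\varphi|^2$, with $\varphi$ running through an orthonormal basis of
holomorphic differentials. The cusps have height zero, so that
\begin{equation}\label{eq:FM}
\ol F\cdot\ol M_t=\mu^{-1}\int\log^+|j|\,dm_{t,\infty}.
\end{equation}
Comparing $\ol M_t-d_t\ol F$ with the flat metric on $\xi_t$ gives
\begin{equation}\label{eq:height}
|tz|^2=d_t\frac{h(z)}{\mu}-\ld z,\xi_t\rd-\sum_v\int g_v(z,\cdot)\,dm_{t,v}
+\ol F\cdot\ol M_t.
\end{equation}
The constant term is found by intersecting with $\ol F$.

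\begin{lemma}\label{lem:size}
On $X$ and on $Y$ we have $|z|^2\ll h(z)+\log p$. For $x$ on $X$ with
$h(x)\geq c_0p$ we have $|x|^2\gg h(x)/\log p$.
\end{lemma}
\begin{proof}
Represent $j(z)$ by $\tau$ in the standard fundamental domain. All cusps of $Z$
have width $p$. So, if $\im\tau\leq p$, a hyperbolic unit disc around $z$ maps to
$Z$ with bounded multiplicity. The mean value inequality, together with Schwarz's
lemma at the cusps, gives
\begin{equation}\label{eq:bergman}
m_{1,\infty}\ll e^{-\im\tau/p}\cdot(\text{hyperbolic measure}).
\end{equation}
Hence $\ol F\cdot\ol M_1\ll\log p$. The class of $M_1$ is $\Omega^1_Z+2F$. On $Y$
this is a multiple of $F$, so the first assertion follows from (\ref{eq:height})
and Lemma~\ref{lem:mumford}. If $z$ in $Y$ lies over a non-cuspidal point $x$ of
$X$, then $|x|^2=\sum_{\gamma\in N}\ld z,\gamma z\rd$. At most three $\gamma$ fix
$z$, and Lemma~\ref{lem:mumford} applies to the others. This gives the first
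assertion on $X$.

By the Hurwitz formula, $\xi_1$ on $X$ is a combination of the $O(p)$ elliptic
points, with coefficients $-1/2$ and $-2/3$. So $|\xi_1|^2\ll p\log p$, by the
first assertion and Lemma~\ref{lem:mumford}. Next we bound the integrals in
(\ref{eq:height}) from above. They vanish for $v\nmid p\infty$. For $v\mid p$ they
are $O(\log p)$, because $d_1\ll p^2$ and $g_v(x,\cdot)$ is bounded on $S_v$ by
the diameter. For $v\mid\infty$, Lemma~\ref{lem:mumford} and (\ref{eq:bergman})
allow us to replace $m_{1,\infty}$ by a multiple of the hyperbolic measure, at the
cost of $O(\log p)$. Then (\ref{eq:fibre}) gives the bound
$O(\log p+\log(2+\log^+|j(x)|_v))$. Since $d_1/\mu$ tends to $1/6$, we find
$|x|^2+|x||\xi_1|\geq h(x)/7$. This implies the second assertion.
\end{proof}

For $f$ of level $p^2$ and $\varphi$ a unit vector of $V_f$, put
$\kappa_f=1+\int_Y\log^+|j|\,|\varphi|^2$. By Schur's lemma this does not depend
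on $\varphi$. For $t$ supported on forms of level $p^2$, (\ref{eq:FM}) gives, on
both curves,
\begin{equation}\label{eq:kappa}
\ol F\cdot\ol M_t\ll p^{-2}\sum_ft_f^2\kappa_f.
\end{equation}
We recall that a newform of level $l=p$ or $p^2$ has Petersson norm
$(f,f)\asymp l\,L(1,\mathrm{Ad}\,f)$ on $\Gamma_0(l)$, and that
$L(1,\mathrm{Ad}\,f)\preceq1$. If $f$ has no CM, then also
$L(1,\mathrm{Ad}\,f)^{-1}\preceq1$, effectively \cite{HL}.

\begin{lemma}\label{lem:kappa}
We have $\kappa_f\preceq1$ if $f$ has no CM, and
$\sum_{f\ \mathrm{CM}}\kappa_f\preceq p^{1/2}$. If $f$ has CM and $h(x)\geq c_0p$,
then $u_{xx}(f)^2\ll p\kappa_f$.
\end{lemma}
\begin{proof}
Let $T$ be the diagonal torus. Let $U$ be the unipotent subgroup that fixes the
cusp $\infty$. Let $Q(\varphi)$ be the integral of $\im\tau\,|\varphi|^2$ over the
neighbourhood $\im\tau>1$ of that cusp. As $G$ permutes the $p^2-1$ cusps
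transitively, $\kappa_f\ll1+p\tr(Q|V_f)$.

The space $V_f^U$ has an orthonormal basis of at most two $T$-eigenvectors. Each
of them has mass at most $1/(p-1)$ on our neighbourhood, and is a power series in
$e^{2\pi i\tau}$ there. So they contribute $O(1/p)$ to the trace. The other
$U$-eigenspaces are $p-1$ lines, permuted by $T$. The pull-back
$\varphi=\sum a_n(f)e^{2\pi in\tau/p}d\tau/p$ of $f$ under $Y\to Y/T=X_0(p^2)$ is a
sum of one vector of squared norm $(f,f)$ from each line. Deligne's bound gives
$Q(\varphi)\preceq p$, so these lines contribute $\preceq p/(f,f)$. Hence
$\kappa_f\preceq1+L(1,\mathrm{Ad}\,f)^{-1}$.

The CM forms come from $\QQ(\sqrt{-p})$, and their number is at most its class
number~$k$. For them $L(s,\mathrm{Ad}\,f)$ is the product of the quadratic
Dirichlet $L$-function and the $L$-function of a Hecke character of infinite
order. The class number formula and the classical zero-free region give
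$L(1,\mathrm{Ad}\,f)^{-1}\preceq p^{1/2}/k$. This proves the first two bounds.

For the last one, take $Z=X$ and $t=e_f$, so that $d_t=2$. The Hodge index theorem
and (\ref{eq:kappa}) give
$$|\xi_t|^2\leq-(\ol M_t-2\ol F)^2\leq4\,\ol F\cdot\ol M_t\ll\kappa_f/p^2.$$
Then (\ref{eq:height}) gives
$|e_fx|^2\ll(h(x)+\kappa_f)/p^2+\sqrt{h(x)\kappa_f}/p$.
\end{proof}

\section{Curves on $Y\times Y$.}
Let $F_1$ and $F_2$ be the two pull-backs of $F$ to $Y\times Y$. Let $\ol P_t$ be
the pull-back of the Poincar\'e bundle, with its canonical metrics, whose height
function is $-\ld tz,w\rd$. Let $C_m$ be the correspondence of cyclic
$m$-isogenies, $\psi(m)$ its degree and $c_m(f)$ its eigenvalue on $V_f$. We have
$T_m=\sum_{k^2\mid m}C_{m/k^2}$. An irreducible curve on $Y\times Y$ is called
\emph{modular} if the two elliptic curves over it are isogenous.

Let $C$ be a reduced curve on $(Y\times Y)_{\Qbar}$, none of whose components is
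contained in a fibre. Put $a=C\cdot F_1$ and $b=C\cdot F_2$. We denote the
endomorphism of $\jac(Y)$ induced by $C$ by $[C]$, and we take traces on
$H^1(Y,\RR)$. Then $P_t\cdot C=\pm\tr(t[C])$ and $C^2\leq2ab-\tr([C][C]^*)$. The
partial derivatives in the first variable of the local equations of $C$ define a
section of $\mathcal{O}(C)\otimes\pr_1^*\Omega^1$ on $C$. It is non-zero on each
component. With $g_Y$ the genus of a component of $Y$, this gives
\begin{equation}\label{eq:adj}
0\leq C^2+(2g_Y-2)a\ll ab+p^3a.
\end{equation}
The same holds with $a$ and $b$ interchanged. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
(P_t\cdot C)^2\ll\tr(t^2)\,(ab+p^3\min(a,b)).
\end{equation}
The next lemma is in the spirit of the characterizations of Hecke correspondences
in \cite{Edi2} and~\cite{CU}.

\begin{lemma}\label{lem:modular}
Suppose that $C$ has no modular component. Then $a,b\gg p^2$. If moreover $C$ is
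defined over $\QQ$, then $a,b\gg p^3$.
\end{lemma}
\begin{proof}
If $C$ is defined over $\QQ$, then $[C]$ commutes with $\Theta=C_2$, by the
Eichler--Shimura relation. In general, let $l<\sqrt p+1$ be the least quadratic
non-residue modulo $p$, and put $\Theta=C_{l^2}=T_l^2-l-1$. Suppose that the Galois
representations of $f$ and $f'$ have a common constituent on an open subgroup.
Then either $f'$ is a twist of $f$ by a character of order at most two, or both
have CM by $\QQ(\sqrt{-p})$. In both cases $a_l(f)^2=a_l(f')^2$. So again $[C]$
commutes with $\Theta$.

The gonality of a component of $Y$ is $\gg p^3$, by \cite{Abr}. Suppose that it
exceeds $2a\deg\Theta$. For $z$ and $z'$ on one component, the divisor
$(C\Theta-\Theta C)(z-z')$ is principal, and therefore zero. As there are no
fibres in $C$, it follows that $C\Theta=\Theta C$ as correspondences.

Consider the finite set of non-cuspidal points $z$ at which some branch of $C$ is
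ramified or takes a cusp as its value. The correspondence $\Theta$ is symmetric,
preserves the cusps and is \'etale elsewhere, so it preserves this set. Its orbits
are infinite, so the set is empty. The same applies to the transpose of $C$. Away
from the cusps, the normalization of $C$ is thus finite \'etale over both factors.
Its components are then given by elements of the commensurator
$\mathrm{PGL}_2^+(\QQ)$ of $\Gamma(p)$, a contradiction.
\end{proof}

Let $\chi_f$ be the character of $V_f$ divided by its dimension. We regard
$\chi(\gamma)$ as a function on $\cF$. To a real function $s$ on $\cF$ we attach
$$t(s)=\sum_f\frac{p}{\dim V_f}\,s(f)\,e_f.$$

\begin{lemma}\label{lem:ample}
Let $\rho\geq1$ and $\|s\|\preceq1$. Suppose that
$$\Av(s\,\chi(\gamma)\lambda_m)\ll\rho\,p^{-1-\delta}\sqrt m$$
for $\gamma=1$ and all $m$, and for $\gamma\neq1$ and $m\leq m_0$. Then there is a
$d\asymp p^{2-\delta}$ such that both classes
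$d(\rho F_1+\rho^{-1}F_2)\pm P_{t(s)}$ are ample.
\end{lemma}
\begin{proof}
Put $t=t(s)$, so that $\tr(t^2)\preceq p^3$. It suffices to make the two classes
nef, and then to double $d$. As $P_t$ has degree zero on the fibres, we have to
show that
$$P_t\cdot C\ll p^{2-\delta}(\rho a+\rho^{-1}b)$$
for $C$ as above and irreducible over $\QQ$. For non-modular $C$ this follows from
(\ref{eq:CS}) and Lemma~\ref{lem:modular}. For modular $C$ we have $a=b$. As $t$
commutes with $G$, we may replace $C$ by the union of its conjugates under the
diagonal action of $G$. Then (\ref{eq:CS}) gives what we want as soon as this union
has degree $\gg p^2m_0$.

Suppose that the degree $m$ of the cyclic isogeny $E\to E'$ over $C$ is divisible
by~$p$. A fibre of the union consists of pairs of such an isogeny and an
isomorphism $\theta\colon E[p]\to E'[p]$, up to scalars. It is stable under the
monodromy group $\mathrm{SL}_2(\ZZ)$. The isogeny has more than $p$ conjugates, and
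its stabilizer $\Gamma_0(m)$ acts by
$$\theta\mapsto\begin{pmatrix}\alpha&0\\ *&\alpha^{-1}\end{pmatrix}\theta
\begin{pmatrix}\alpha&*\\0&\alpha^{-1}\end{pmatrix}^{-1},$$
with $\alpha$ and the two entries $*$ arbitrary. All orbits of this action have at
least $p(p-1)/4$ elements. So the union has degree $\gg p^3$.

Otherwise $C=\gamma C_m$, with $\gamma$ in $G$. Non-trivial conjugacy classes have
$\gg p^2$ elements, so only the cases listed in the hypothesis remain. They follow
from the identity $\tr(t\gamma T_m)=2p^3\sqrt m\,\Av(s\,\chi(\gamma)\lambda_m)$ and
M\"obius inversion.
\end{proof}

\section{An inequality of Vojta type.}
For an adelic line bundle $\ol D$, let $\widehat\chi(\ol D)$ be the arithmetic
Euler characteristic of its space of global sections, with the supremum norms. Our
metrics are semipositive only along the fibres, so we need the following variant of
the arithmetic Hilbert--Samuel theorem.

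\begin{lemma}\label{lem:HS}
Let $\ol B_0$ on $Y\times Y$ and $\ol B_1$ on $Y$ be semipositive adelic line
bundles, and put $\ol D=\ol B_0-\pr_2^*\ol B_1$. If $D$ is ample, then
$\widehat\chi(n\ol D)\geq n^3\ol D^3/6-o(n^3)$.
\end{lemma}
\begin{proof}
We approximate $\ol B_0$ and $\ol B_1$ by semipositive model metrics, mix in a
small multiple of an ample model of $D$, and pass to a multiple. Then $\ol D$ is
given by a line bundle $\cD$ on a model $\mathcal{Z}$ of $Y\times Y$ and a smooth
weight $\phi$. Here $\cD$ is ample relative to a model $\mathcal{Y}$ of the second
factor, and $dd^c\phi$ is positive on the fibres of $\pr_2$. We may also suppose
that $\cD_0=\cD+W$ is ample, for some effective vertical Cartier divisor~$W$.

For large $n$, relative ampleness gives $H^i(\mathcal{Z},n\cD)=0$ for $i\geq2$,
because $\mathcal{Y}$ is a relative curve over $\ZZ$. So $n\cD_0$ has no higher
cohomology on the scheme $nW$. The index of $H^0(n\cD)$ in $H^0(n\cD_0)$ is at most
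the order of $H^0(nW,n\cD_0)$. By Riemann--Roch, the logarithm of that order is
$$\sum_{k<n}\tfrac12(n\cD_0-kW)^2\cdot W+O(n^2)=n^3(\cD_0^3-\cD^3)/6+O(n^2).$$
The Hilbert--Samuel theorem for $\cD_0$ \cite{Zhang} now proves the lemma for $\cD$
with any continuous semipositive weight.

Let $\phi_0$ be the largest semipositive weight below $\phi$. It gives the same
supremum norms as $\phi$. It is a uniform limit of smooth positive weights $\phi'$,
and $\int(\phi-\phi_0)(dd^c\phi_0)^2=0$; see \cite{BB}. Put $u=\phi-\phi'$ and
$\omega_s=dd^c(\phi'+su)$. We claim that
\begin{equation}\label{eq:energy}
\int_0^1\!\!\int u\,\omega_s^2\,ds\leq\int u\,\omega_0^2.
\end{equation}
The left side is a positive multiple of $(\cD,\phi)^3-(\cD,\phi')^3$. The right side
tends to zero as $\phi'\to\phi_0$. So the claim gives
$(\cD,\phi)^3\leq(\cD,\phi_0)^3$, and finishes the proof.

To prove it, let $k_s$ be the $L^2$ metric that $\phi'+su$ defines on the vector
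bundle $\pr_{2*}(nD+\pr_1^*\Omega^1)$. Let $R_s$ be its curvature, normalized as for
Chern forms, and let $\Pi_s(\cdot)$ denote Toeplitz operators on the fibres. Each
$\omega_s$ is positive on the fibres. So the theorem of Ma and Zhang (\cite{MZ}, see
also \cite[Theorem~2.2]{Finski}) gives $R_s=n\Pi_s(\omega_s^H)+O(1)$ in operator
norm, where $\omega_s^H$ is the horizontal part of $\omega_s$. As
$k_s^{-1}\dot k_s=-n\Pi_s(u)$, Donaldson's functional is
$$\int_0^1\!\!\int_Y\tr(k_s^{-1}\dot k_sR_s)\,ds
=-\frac{n^3}2\int_0^1\!\!\int u\,\omega_s^2\,ds+O(n^2).$$
This functional does not depend on the path from $k_0$ to $k_1$. It is convex along
the path $k_0e^{sA}$, where $e^A=\Pi_0(e^{-nu})$; see \cite{Don}. Hence it is at
least $\int\tr(AR_0)$. The logarithm is operator concave, so $A\geq-n\Pi_0(u)$.
Since $R_0\geq0$ for large $n$, we get
$$\int\tr(AR_0)\geq-n\int\tr(\Pi_0(u)R_0)=-\frac{n^3}2\int u\,\omega_0^2+O(n^2).$$
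This proves (\ref{eq:energy}).
\end{proof}

\begin{proposition}\label{prop:vojta}
Let $j_1$ and $j_2$ be algebraic non-CM $j$-invariants, with heights
$h_2\geq h_1\geq\log p$. Put $\rho=\sqrt{h_2/h_1}$ and
$A=d(\rho F_1+\rho^{-1}F_2)$, and suppose that both classes $A\pm P_t$ are ample.
Let $\Sigma$ be a non-empty set of $O(p^4)$ points of $Y\times Y$ over $(j_1,j_2)$,
stable under the diagonal action of $G$, with at most $k$ points on any modular
curve. Let $0<r\leq c_1d/(p^{5/2}+k)$, with $c_1$ a small enough constant. Then
$$\frac1{|\Sigma|}\sum_{(z,w)\in\Sigma}\ld tz,w\rd\leq
O\Bigl(\bigl(r+d/p^3\bigr)\sqrt{h_1h_2}
+\frac{d\rho\;\ol F\cdot\ol M_t}{r^2\,|\Sigma|}\Bigr).$$
\end{proposition}
\begin{proof}
The statement is homogeneous in $(t,d,r)$, and ampleness is an open condition. So we
may perturb the parameters, including $\rho$, and rescale. Then
$\ol D_\pm=2\ol A\pm\ol P_t$ are adelic line bundles, and $r_1=r\rho$ and
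$r_2=r/\rho$ are integers.

\emph{Independence of jets.} Blow up the ideal $\mathfrak{a}$ generated, at each
point of $\Sigma$, by $(j(z)-j_1)^{r_1}$ and $(j(w)-j_2)^{r_2}$. Let $\mathcal{E}$
be the exceptional divisor. We show that $A-\mathcal{E}$ is nef. A fibre contains
$O(p)$ points of $\Sigma$. A modular curve contains at most $k$ of them, and is
\'etale over both factors at these points. So neither is an obstruction.

Let $C$ be another irreducible curve. We argue as in Dyson's lemma. At a point of
$\Sigma$, give the two coordinates the weights $r_2$ and $r_1$. The local
contribution $e$ to $\mathcal{E}\cdot C$ is the weighted order of the equation
of~$C$. The derivative of that equation in the first variable has order at least
$e-r_2$. So it meets $C$ with multiplicity at least $e(e-r_2)/r^2$. By
(\ref{eq:adj}) and Lemma~\ref{lem:modular}, $\sum_\Sigma e(e-r_2)\ll r^2pab$. Hence
$$\sum_\Sigma e\ll rp^4+rp^{5/2}\sqrt{ab}\ll rp^{5/2}\sqrt{ab},$$
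whereas $A\cdot C\geq d\sqrt{ab}$. So $A-\mathcal{E}$ is nef, and $D_+-\mathcal{E}$
is ample. For large $n$, the space $H^0(nD_+)$ therefore surjects onto the sections
modulo $\mathfrak{a}^n$. In particular the Taylor coefficients of index
$(\alpha,\beta)$ with $\alpha/r_1+\beta/r_2<n$, at all points of $\Sigma$, are
independent linear forms. There are $(1+o(1))n^2r^2/2$ of them at each point.

\emph{Size of a leading coefficient.} Let $(z,w)$ be in $\Sigma$. For each $v$ we
choose a disc around $z$, with a coordinate $\zeta_v$ that vanishes at $z$ and
identifies it with the open unit disc. For finite $v$ we take the component of the
complement of $S_v$ that contains $z$. For infinite $v$ we take
$$\zeta_v=(j-j_1)\big/\bigl(p^{-10}\min(1,|j_1|_v,|j_1-1728|_v)\bigr).$$
Let $b_v$ be the value at $z$ of $g_v(z,\cdot)+\log|\zeta_v|$. It is zero for
$v\nmid p\infty$, and $O(\log p)$ for $v\mid p$. For $v\mid\infty$ it is bounded
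from above by means of (\ref{eq:fibre}) and Lemma~\ref{lem:mumford}. Altogether
$\sum_vb_v\leq O(h_1)$. Metrize the cotangent line at $z$ by $\|d\zeta_v\|=1$. By
(\ref{eq:neron}) and Lemma~\ref{lem:size}, its degree is
$$|z|^2-2h_1/\mu+\sum_vb_v\leq O(h_1).$$
We do the same at $w$.

For finite $v$, a local generator of $D_+$ has constant norm on the product of the
two discs, as the metric is flat there in each variable. For infinite $v$, the discs
have hyperbolic diameter $O(p^{-10})$. Also $\tr(t^2)\ll d^2$, because
$(A+P_t)^2>0$. With (\ref{eq:bergman}) this shows that the logarithm of the norm of
a suitable generator varies by $O(d\rho/p^3)$.

Consider the sections of $nD_+$ whose coefficients at $(z,w)$ of smaller weight than
$(\alpha,\beta)$ vanish. By Cauchy's inequalities, the coefficient of index
$(\alpha,\beta)$ is a linear form on this space, of height at most
\begin{equation}\label{eq:coef}
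-n\ld tz,w\rd+O\bigl(n(r+d/p^3)\sqrt{h_1h_2}\bigr).
\end{equation}
Here we used that $\alpha h_1+\beta h_2\ll nr\sqrt{h_1h_2}$.

\emph{The slope inequality.} Filter $H^0(nD_+)$ by the successive vanishing of these
coefficients, taken in order of weight. Complete the flag by evaluating at points of
$\ol D_+$-height at most zero. Such points are Zariski dense. Indeed, on each
geometric component, the heights of the points over a pair of roots of unity add up
to zero. Thus $\widehat\chi(n\ol D_+)$ is at most the sum of the terms
(\ref{eq:coef}), up to $o(n^3)$. Evaluation alone shows that
$\widehat\chi(n\ol D_-)\leq o(n^3)$.

Lemma~\ref{lem:HS} applies to $\ol D_\pm$, after a limit argument. The bundle
$$\pm\ol P_t+\frac1{2l}\,\pr_1^*\ol M_t+\frac l2\,\pr_2^*\ol M_1$$
is pulled back from the jacobian, with height $|tz\mp lw|^2/2l$, so it is
semipositive. Moreover $\ol F$ is a uniform limit of semipositive metrics $\ol F'$
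for which $2d\rho\ol F'-\ol M_t/2l$ is semipositive for large $l$. To get these, mix
$\ol F$ with $\eta\ol M_t$ plus a semipositive metric on the ample class
$F-\eta M_t$, for a small $\eta$. We conclude that $\ol D_-^3\leq0$, and that
$$3r^2\sum_\Sigma\Bigl(\ld tz,w\rd-O\bigl((r+d/p^3)\sqrt{h_1h_2}\bigr)\Bigr)
\leq-\ol D_+^3\leq-\ol D_+^3-\ol D_-^3.$$
As $\ol F^2=0$, the right side is $-12\,\ol A\cdot\ol P_t^2$. By the formula of
Faltings and Hriljac, the Deligne pairing of $\ol P_t$ with itself along either
projection is numerically $-\ol M_t$. So the right side is
$O(d\rho\,\ol F\cdot\ol M_t)$.
\end{proof}

\section{The Petersson formula, and the proof of Proposition~\ref{prop4}.}
Petersson's formula at level $p^2$ and Weil's bound \cite[Ch.~14]{IK} give, for
$m\leq p^3$,
\begin{equation}\label{eq:bessel}
\Bigl\|1_{\cF^+}\sum b_m\lambda_m\Bigr\|^2\preceq
\sum b_m^2+p^{-3}\Bigl(\sum|b_m|\sqrt m\Bigr)^2.
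\end{equation}
Let $\cP^\pm$ be the set of pairs $(\eta,\tilde f)$, where $\eta$ is a character
modulo $p$ with $\eta^2\neq1$ and $\eta(-1)=\pm1$, and $\tilde f$ is a newform of
weight two, level $p$ and character $\eta^2$. The twist $f=\tilde f\otimes\eta^{-1}$
is a non-CM form of level $p^2$ in $\cF$, and $V_f$ is the principal series
$\pi(\eta,\eta^{-1})$. By \cite[Table~2.2]{Edi}, $f$ is in $\cF^+$ if and only if
$\eta(-1)=1$. Each such $f$ comes from two pairs. Give a pair the weight
$\varpi=1/(4\pi n^\pm(\tilde f,\tilde f))$, with $n^\pm$ the number of
characters~$\eta$. Then $p^{-2}\preceq\varpi\preceq p^{-2}$.

\begin{lemma}\label{lem:pet}
Let $\alpha\in\FF_p^*$, $m\leq p^3$ and $\theta\in\{2/3,1\}$. Let $\epsilon(\alpha)$
be the mean of $\eta(\alpha)$ over the $n^\pm$ characters. Then, for all $n$,
$$\sum_{\cP^\pm}\varpi\,\eta(\alpha)\lambda_m(f)\lambda_n(f)-\epsilon(\alpha)1_{m=n}
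\preceq p^{-1}\bigl(\sqrt{mn}/p\bigr)^\theta.$$
\end{lemma}
\begin{proof}
By Petersson's formula at level $p$, the left side is
$$-2\pi\sum_{p\mid c}c^{-1}J_1\bigl(4\pi\sqrt{mn}/c\bigr)
\sum_{k\in(\ZZ/c\ZZ)^*}\epsilon(\alpha'k^2)\,e^{2\pi i(mk+nk^{-1})/c},$$
for some $\alpha'$ in $\FF_p^*$. The function $k\mapsto\epsilon(\alpha'k^2)$ is the
sum of a constant of size $O(1/p)$ and a bounded function supported on at most four
classes modulo~$p$. So Weil's bound shows that the inner sum is
$\ll(m,n,c)^{1/2}c^{1/2+\varepsilon}$; the classes are detected by additive
characters. If $p^2\nmid c$ we gain a factor $p^{-1/2}$, because the factor of the
sum at $p$ is then bounded. Now use $J_1(x)\ll x^\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop4}]
For $f$ in $\cF^+$ we have $L'(f,1)=2\sum_n\lambda_n(f)n^{-1/2}E_1(2\pi n/p)$, where
$E_1$ is the exponential integral. Lemma~\ref{lem:pet} with $\theta=1$ gives
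$\sum_{\cP^+}\varpi L'(f,1)^2\preceq1$. For $k\leq m_0^4$ it also gives
$$\sum_{\cP^+}\varpi L'(f,1)\lambda_k(f)
=2k^{-1/2}(\log(p/k)-c_2)+O(p^{-1/2}),$$
with $c_2$ a constant. Write $H=\sum b_m\lambda_m$, and put
$z_l=\sum_mb_{lm}m^{-1/2}$. With $\Lambda$ the von Mangoldt function, the Hecke
relations give
$$\sum_{\cP^+}\varpi L'(f,1)H^2=2(\log p-c_2)\sum_lz_l^2
-4\sum_{l,k}\frac{\Lambda(k)}{\sqrt k}z_lz_{lk}+O\Bigl(p^{-1/4}\sum b_m^2\Bigr).$$
By Cauchy--Schwarz, the double sum is at most
$$\Bigl(\sum_{l,k}\frac{\Lambda(k)}kz_l^2\Bigr)^{1/2}
\Bigl(\sum_{l,k}\Lambda(k)z_{lk}^2\Bigr)^{1/2}\leq(\log m_0^2+O(1))\sum z_l^2,$$
where $k\leq m_0^2$. M\"obius inversion gives $\sum b_m^2\preceq\sum z_l^2$. Together
with (\ref{eq:bessel}), this yields
$$\Av(H)^2\preceq\sum b_m^2\preceq\sum_{\cP^+}\varpi L'(f,1)H^2
\preceq\Av(H^4\,1_\cR)^{1/2}.\qedhere$$
\end{proof}

The forms coming from $\cP^-$ do not occur on $X$. We use them as follows.

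\begin{lemma}\label{lem:extend}
Let $\rho\geq1$. Let $u$ be a function on $\cF^+$ with $\|u\|\leq1$, and put
$\tau_m=\Av(u\lambda_m)$. Suppose that
\begin{itemize}
\item[(a)] $\sum_{m\leq m_1}|\tau_m|\sqrt m\ll\rho\,p^{9/10}$;
\item[(b)] $\tau_m\ll\rho\,p^{-1/4}$ and
$\Av(u\,\chi(\gamma)\lambda_m)\ll\rho\,p^{-5/4}$, for $m\leq m_0$ and $\gamma\neq1$.
\end{itemize}
Then there is a function $u'$ on the forms coming from $\cP^-$ such that $s=u+u'$
satisfies the hypotheses of Lemma~\ref{lem:ample}.
\end{lemma}
\begin{proof}
Let $S$ be the set of $m$ with $|\tau_m|>\rho\,p^{-1-\delta}\sqrt m$. Its elements are
less than $p^3$, by Deligne's bound. Put $\sigma=\sum_S\tau_m^2$, so that
$\sum_S|\tau_m|\sqrt m\leq p^{1+\delta}\sigma/\rho$. As
$\sigma=\Av(u\sum_S\tau_m\lambda_m)$, the bound (\ref{eq:bessel}) gives
$\sigma^2\preceq\sigma+p^{-1+2\delta}\sigma^2$. Hence $\sigma\preceq1$, and
\begin{equation}\label{eq:deg}
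\sum_{m\in S}|\tau_m|\sqrt m\preceq p^{1+\delta}/\rho,\qquad
\sum_{m\in S,\ m\leq m_1}|\tau_m|\sqrt m\preceq p^{19/20+\delta}.
\end{equation}
The second bound follows from the first and (a), by taking the geometric mean.

Write $\sum_{\cP^-}\varpi\lambda_m\lambda_n=1_{m=n}+\Delta_{mn}$, and put
$r_n=\sum_{m\in S,\,m>m_1}\tau_m\Delta_{mn}$. The two cases of Lemma~\ref{lem:pet} give
$$r_n\preceq p^{-1+\delta}\sqrt n,\qquad
r_n\preceq p^{1+\delta}m_1^{-1/6}p^{-5/3}n^{1/3}=p^{-7/8+\delta}n^{1/3}.$$
By the second bound, $r_n\ll p^{-1-\delta}\sqrt n$ for $n>p^{4/5}$. Now put
$$b_m=-\tau_m1_{m\in S}+r_m1_{m\leq p^{4/5}},\qquad
u'(f)=p^2\sum_{(\eta,\tilde f)\mapsto f}\varpi\sum_mb_m\lambda_m(f).$$
Then $\sum b_m^2\preceq1$ and $\sum_{m\leq m_1}|b_m|\sqrt m\preceq p^{19/20+\delta}$.
We find
$$\Av(s\lambda_n)=\tau_n1_{n\notin S}-r_n1_{n>p^{4/5}}+\sum_{m\leq m_1}b_m\Delta_{mn}.$$
Each of the three terms is $\ll\rho\,p^{-1-\delta}\sqrt n$.

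To bound $\|u'\|$, use Lemma~\ref{lem:pet} with $\theta=1$ for the part $m\leq m_1$,
and with $\theta=2/3$ for the part $m>m_1$. This gives
$$\|u'\|^2\preceq1+p^{-2}\bigl(p^{19/20+\delta}\bigr)^2
+p^{-5/3}\bigl(p^{1+\delta}m_1^{-1/6}\bigr)^2\preceq1.$$

Finally, let $\gamma\neq1$ and $n\leq m_0$. On the principal series,
$(p+1)\chi_f(\gamma)$ is $0$, $1$ or $\eta(\alpha)+\eta(\alpha^{-1})$, according to
the class of $\gamma$ \cite[Table~2.1]{Edi}. So Lemma~\ref{lem:pet}, (\ref{eq:deg})
and (b) give
$$\Av(u'\chi(\gamma)\lambda_n)\ll p^{-1}\bigl(|b_n|+p^{-1+2\delta}\sqrt n\bigr)
\ll\rho\,p^{-5/4}.\qedhere$$
\end{proof}

\section{The proof of Theorem~\ref{thm3}.}
It remains to verify (a) and (b) for the functions that interest us. Let
$\sigma_f(\gamma)$ be the eigenvalue of $\pr_N\gamma\,\pr_N$ on the line $V_f^N$,
where $\pr_N$ is the projector on the $N$-invariants. For a function $u$ on $\cF^+$,
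put
$$\ell_u(\gamma,m)=\Av(u\,\sigma(\gamma)\,c_m).$$
We say that $u$ has \emph{type} $(\rho,\beta)$ if, for some index $k$ and for all
$\gamma$ and $m$,
$$\ell_u(\gamma,m)\leq O\bigl(\rho\,p^{-2}\psi(m)\log2m+\beta\,1_{m=k}1_{\gamma\in N}\bigr).$$
This is only an upper bound. The correspondence $\pr_N\gamma\,\pr_NC_m$ on $X$ is
effective, of degree $\psi(m)$. It sends $x$ to points of height $\ll h(x)+\log m$.
So Lemma~\ref{lem:mumford} gives the following, for $x$ and $y$ as in the theorem
with $h(x)\leq h(y)$.
\begin{itemize}
\item If the curves are not isogenous, $u_{xy}$ has type $(\sqrt{h(y)/h(x)},0)$.
\item The function $u_{xx}$ has type $(1,1)$. Here we also use Lemma~\ref{lem:size},
and that $x$ is non-CM.
\end{itemize}
The Lefschetz formula on $X$ shows in the same way that $1_{\cF^+}$ has type $(1,1)$.
The product $C_kC_m$ is a sum of correspondences $C_n$, in which $C_1$ occurs
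$\psi(k)1_{m=k}$ times. Hence $c_k1_{\cF^+}$ has type $(\psi(k)\log2k,\psi(k))$.

Linear relations with positive coefficients turn these upper bounds into bounds for
absolute values.

\begin{lemma}\label{lem:positive}
If $u$ has type $(\rho,\beta)$, then
\begin{align}
\sum_{m\leq m_1}|\Av(ua_m)|&\preceq\rho\,p^{1/2}+\beta\,p^{7/8},\label{eq:p1}\\
\sum_{m\leq p}|\Av(uc_m)|/\sqrt m&\preceq\rho\,p^{-1/2}+\beta,\label{eq:p2}\\
\sum_{\gamma\in G/N}|\ell_u(\gamma,m)|&\ll\rho\,\psi(m)\log2m+\beta.\label{eq:p3}
\end{align}
For every function $u$ on $\cF^+$ and every $\gamma\neq1$ we have
\begin{equation}\label{eq:p4}
\Av(u\,\chi(\gamma)c_m)\ll p^{-1}|\Av(uc_m)|+p^{-2}\sum_{\gamma'\in G/N}|\ell_u(\gamma',m)|.
\end{equation}
\end{lemma}
\begin{proof}
Let $p\leq M\leq m_1$. For $f$ in $\cF^+$ we have $f(i/M)=-(M/p)^2f(iM/p^2)$, and
$a_n(f)=0$ if $p$ divides $n$. So $\sum_mW(m)c_m(f)=0$, where
$$W(m)=\sum_{p\nmid k}\Bigl(e^{-2\pi mk^2/M}+(M/p)^2e^{-2\pi mk^2M/p^2}\Bigr).$$
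Therefore $\sum W(m)|\ell_u(1,m)|$ is twice the sum of the positive terms
$W(m)\ell_u(1,m)$. As $W(m)\ll M^{3/2}/p$, it is
$\preceq\rho M^2/p^2+\beta M^{3/2}/p$. On the other hand $W(m)\gg\sqrt{M/m}$ for
$m\leq M$. The choices $M=m_1$ and $M=p$ give (\ref{eq:p1}) and (\ref{eq:p2}). In the
same way, (\ref{eq:p3}) follows from $\sum_{G/N}\sigma_f(\gamma)=0$.

For (\ref{eq:p4}), note that $\chi_f(\gamma)$ is the mean of $\sigma_f$ over the
conjugacy class of $\gamma$. This class has $\gg p^2$ elements, and lies on a quadric
$\tr^2=\alpha\det$ in the projective space of matrices. A coset of $N$ is a union of
two lines, on which $\det$ is anisotropic. Such a line can lie on the quadric only if
the trace vanishes on it, and then it lies in $N$. So the class meets each coset other
than $N$ in at most four elements.
\end{proof}

\begin{lemma}\label{lem:orth}
Put $g_0=\Av(1_{\cF^+})$, so that $g_0\asymp1$. For $m,n\leq m_0$ we have
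$$\Av(c_mc_n1_{\cF^+})=g_0\,\psi(m)1_{m=n}+O(\psi(m)\psi(n)/p).$$
\end{lemma}
\begin{proof}
It suffices to show that $\sum_{\gamma\in N}\tr(\gamma C_k)\ll p^2\psi(k)$ on $Y$, for
$1<k\leq m_0^2$. The class function $\tr(\gamma C_k)$ has sum zero over $G$. It is at
most $4\psi(k)$, by the Lefschetz formula. So it is $O(p\psi(k))$ for $\gamma\neq1$.
An endomorphism of an elliptic curve that is not an integer, but is scalar on the
$p$-torsion, has degree at least $p^2/4$. So $C_k$ meets the diagonal only at the
cusps, and $\tr(C_k)\ll p^2\psi(k)$.
\end{proof}

We now define $H_x=\sum_{m\leq m_0}\beta_m(x)c_m$ on $\cF^+$, where
$$\beta_m(x)=\Av(u_{xx}c_m)/(g_0\psi(m)).$$
By (\ref{eq:p2}), $\sum|\beta_m(x)|\psi(m)/\sqrt m\preceq1$. Hence $|H_x|\preceq1$, and
\begin{equation}\label{eq:beta}
\sum_m|\beta_m(x)|\,\psi(m)\preceq\sqrt{m_0}.
\end{equation}
Lemma~\ref{lem:orth} gives
$$\Av(H_xH_y)=g_0\sum_m\beta_m(x)\beta_m(y)\psi(m)+O(p^{-1/2}).$$
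For $m>1$ both $\beta_m(x)$ and $\beta_m(y)$ are at most $O(p^{-2}\log p)$. So, by
(\ref{eq:beta}), the negative terms of the sum add up to $O(1/p)$. The term $m=1$ is
$\gg(\log p)^{-2}$, by Lemma~\ref{lem:size}. Thus $\Av(H_xH_y)\gg(\log p)^{-2}$.

We treat the two remaining estimates together. In the first case the curves of $x$
and $y$ are not isogenous, $h(x)\leq h(y)$, and we put $H=0$. In the second case
$y=x$, and we put $H=H_x$. In both cases put
$$u=u_{xy}-H,\qquad\rho=\sqrt{h(y)/h(x)},\qquad\tilde u=u/\max(1,\|u\|).$$
In the first case, conditions (a) and (b) of Lemma~\ref{lem:extend} for $\tilde u$
follow at once from Lemma~\ref{lem:positive}. In the second case,
Lemma~\ref{lem:orth} and (\ref{eq:beta}) give
\begin{equation}\label{eq:resid}
\Av(uc_m)\preceq\psi(m)\sqrt{m_0}/p\quad(m\leq m_0),\qquad\Av(uH)\preceq m_0/p.
\end{equation}
Apply (\ref{eq:p1}) and (\ref{eq:p3}) to $u_{xx}$ and to each $c_k1_{\cF^+}$, and add
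the results, using (\ref{eq:beta}). This gives (a), since
$\sqrt{m_0}\,p^{7/8}<p^{8/9}$. With (\ref{eq:p4}) and (\ref{eq:resid}) it also
gives~(b).

Let $s=\tilde u+u'$ be given by Lemma~\ref{lem:extend}, and put $t=t(s)$.
Lemma~\ref{lem:ample} provides a $d\asymp p^{2-\delta}$. For a CM form $f$ we have
$s(f)^2\preceq p\kappa_f$, by Lemma~\ref{lem:kappa} and the inequality
$u_{xy}^2\leq u_{xx}u_{yy}$. So that lemma and (\ref{eq:kappa}) give, on $Y$,
$$\ol F\cdot\ol M_t\preceq\|s\|^2+p^{-1}\sum_{f\ \mathrm{CM}}\kappa_f^2\preceq1.$$

Choose $z$ and $w$ on $Y$ over $x$ and $y$, with $w=z$ in the second case. Let $\Sigma$
be the union of the $G$-orbits of the points $(z,\gamma w)$, for $\gamma$ in $N$. In the
second case we omit $\gamma=1$. Then $|\Sigma|\asymp p^4$, and $\ld t\,\cdot,\cdot\rd$
is constant on each orbit. In the first case no modular curve meets $\Sigma$. In the
second case only the graphs of non-trivial elements of $G$ do. Each of these contains
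$O(p^2)$ points of $\Sigma$, because centralizers have order $O(p)$. So
Proposition~\ref{prop:vojta} applies with $r=p^{-1-\delta/3}$. It bounds the mean of
$\ld tz,\gamma w\rd$ from above by a quantity that is
$$\preceq p^{-1-\delta/3}\sqrt{h(x)h(y)}+\rho\,p^{-\delta/3}
\preceq p^{-1-\delta/3}\sqrt{h(x)h(y)}.$$
The last step uses that $h(x)\geq c_0p$.

In the second case we must still account for $\gamma=1$. Apply
Proposition~\ref{prop:vojta} to the orbit of $(z,z)$, with $k=|G|$, $r=p^{-1/2}$ and
$d$ a large constant times $p^{5/2}$. It gives
$\ld tz,z\rd\leq O_\varepsilon(p^{-1/2+\varepsilon}h(x))$, which is negligible after
division by $|N|$.

In both cases we have
$$\sum_{\gamma\in N}\ld tz,\gamma w\rd=\ld tx,y\rd
=\sqrt{h(x)h(y)}\;\Av\Bigl(\frac p{\dim V_f}\,\tilde u\,(u+H)\Bigr).$$
So the last average is at most $O_\varepsilon(p^{-\delta/3+\varepsilon})$. The
contribution of $H$ to it is $\preceq m_0/p$, by (\ref{eq:resid}) and because
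$p/\dim V_f=1+O(1/p)$. Hence $\min(\|u\|,\|u\|^2)\preceq p^{-\delta/3}$, and
$\|u\|\ll p^{-\delta/7}$. This proves Theorem~\ref{thm3}, and with it
Theorems \ref{thm2} and~\ref{thm1}.\hfill$\Box$

\end{document}
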